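\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\bb}{\mathsf b}
\newcommand{\cc}{\mathsf c}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}

\begin{document}
\title[Membranes in waveguides]{On global dynamics of relativistic membranes in
waveguides: nonlinear stability of travelling waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A relativistic membrane is a timelike minimal submanifold of Minkowski space. In a
waveguide with a single unbounded direction, part of a disturbance travels along the
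guide without any decay. The rest decays like $t^{-1/2}$, the critical rate for the cubic
nonlinearity.

We construct global smooth membranes over $\R\times\T$, in any codimension. The
cross-section $\T$ may be any circle, almost any rectangular torus, or almost any flat
torus of any dimension. We prove the following.

\smallskip
\noindent$\bullet$ The flat membrane, and every outgoing pair of travelling waves of
arbitrary size, is globally stable under small compactly supported perturbations.

\noindent$\bullet$ The solution converges uniformly to a sum of two travelling waves, and
the rescaled energy of each transverse frequency has a limit.

\noindent$\bullet$ Small irrotational flows of the Chaplygin gas stay smooth for all time
in every straight planar channel and in almost every rectangular duct.

\smallskip
\noindent The proof has two main features.

\smallskip
\noindent$\bullet$ The non-decaying part is controlled by the separation of left- and
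right-travelling waves, the mechanism that He, Xu and Yu used for Alfv\'en waves.

\noindent$\bullet$ The transverse waves never separate. A null structure and an arithmetic
property of $\T$ prevent their resonances from moving energy between frequencies.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The relativistic membrane is the simplest model of an extended object that moves under its
own tension. The same equation governs scalar Born--Infeld fields and irrotational flows
of the Chaplygin gas. Its plane waves are exceptional, since a profile of any shape and
size moves at the speed of light without steepening. In the whole space of dimension at
least two, a localized disturbance spreads out and decays, and this decay yields global
existence. In a waveguide the plane waves have finite energy, and a typical localized
disturbance produces them.

Let $\T=\R^d/\Lambda$ be a flat torus, $d\ge1$, with dual lattice
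$\Lambda^*=\{\xi:\xi\cdot\Lambda\subset2\pi\Z\}$. We use coordinates
$(t,y,x)\in\R\times\R\times\T$ and the metric $\eta=-dt^2+dy^2+|dx|^2$. The graph of a map
$\phi$ with values in $\R^q$ is a membrane if
\begin{equation}\label{eq}
g^{\alpha\beta}\p_\alpha\p_\beta\phi=0,\qquad
g_{\alpha\beta}=\eta_{\alpha\beta}+\p_\alpha\phi\cdot\p_\beta\phi .
\end{equation}
By a solution we always mean a smooth solution for which $g$ is Lorentzian. The
coordinates of a minimal submanifold are harmonic functions on it, so solutions also
satisfy
\begin{equation}\label{div}
\p_\alpha\big(\sqrt{-\det g}\,g^{\alpha\beta}\p_\beta\phi\big)=0 .
\end{equation}
We write $\bar\phi$ for the average of $\phi$ over $\T$, and $\wt\phi=\phi-\bar\phi$.

A linear analysis shows what is at stake. The Fourier coefficient of frequency
$\xi\in\Lambda^*$ of a linear wave satisfies $(\p_t^2-\p_y^2+|\xi|^2)\wh\phi=0$.
\begin{enumerate}
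\item[Case 1.] $\xi=0$. The average is a sum of a left- and a right-travelling wave. It
does not decay.
\item[Case 2.] $\xi\neq0$. We obtain infinitely many Klein--Gordon fields on the line.
They decay like $t^{-1/2}$. As \eqref{eq} is cubic, their interaction is of size $t^{-1}$
and is not integrable.
\end{enumerate}
The problem we address is whether small localized data for \eqref{eq} nevertheless give
global solutions.

\subsection{Main theorem (first version) and earlier work}

Let
\[
\mathcal K=\{p=(\omega,\xi):\ \xi\in\Lambda^*\setminus\{0\},\ \omega=\pm|\xi|\}.
\]
A \emph{quartet} is an element $(p_1,\dots,p_4)$ of $\mathcal K^4$ with
$\xi_1+\dots+\xi_4=0$. We put $\Omega=\omega_1+\dots+\omega_4$ and $M=\max_j|\xi_j|$.

\begin{definition}\label{adm}
The torus $\T$ is \emph{admissible} if there are $\gamma>0$ and $r\in\mathbb N$ such that
every quartet has one of the following properties:
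\begin{enumerate}
\item[(a)] $|\Omega|\ge\gamma M^{-r}$;
\item[(b)] $\Omega=0$, and $p_1,\dots,p_4$ are multiples of one vector;
\item[(c)] $\omega_1,\dots,\omega_4$ form two pairs of opposite numbers.
\end{enumerate}
\end{definition}

\begin{proposition}\label{generic}
Every circle is admissible. For each $d\ge2$, almost every rectangular torus and almost
every flat torus is admissible. So is a rectangular $2$-torus whose sides have ratio
$2^{1/10}$.
\end{proposition}

Fix $R\ge1$ and smooth maps $f_\pm:\R\to\R^q$ whose derivatives have compact support in
$[-R,0)$. We call
\[
\phi^0(t,y)=f_+(t+y)+f_-(t-y)
\]
an \emph{outgoing pair}. Near any point with $t\ge0$ one of the two summands is constant.
For a single summand $f$, with null covector $l=d(t\pm y)$, we have
$g^{\alpha\beta}=\eta^{\alpha\beta}-|f'|^2l^\alpha l^\beta$ and
$g^{\alpha\beta}l_\alpha l_\beta=0$. Hence $\phi^0$ is a solution for $t\ge0$. The choice
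$f_\pm=0$ is the flat membrane.

\begin{theorem}[First version]\label{first}
Let $\T$ be admissible. There is an integer $N_*$, depending only on $\T$, such that for
every outgoing pair $\phi^0$ there is $\eps_0>0$ with the following property. If
$\psi_0,\psi_1$ are smooth, supported in $\{|y|\le R\}$, and
\begin{equation}\label{small}
\|\psi_0\|_{H^{N_*+1}(\R\times\T)}+\|\psi_1\|_{H^{N_*}(\R\times\T)}\le\eps\le\eps_0,
\end{equation}
then \eqref{eq} has a unique solution for all $t\ge0$ with
$(\phi,\p_t\phi)=(\phi^0+\psi_0,\p_t\phi^0+\psi_1)$ at $t=0$.
\end{theorem}

\begin{remark}
No smallness is asked of $f_\pm$, and no symmetry of the perturbation. For $d=1$ the
theorem answers the question above for every cylinder. For $d\ge2$ it does not cover every
torus; see Section \ref{further}.
\end{remark}

We now review earlier results. On $\R^n$, small data global existence for \eqref{eq} is
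due to Brendle \cite{Br} and Lindblad \cite{Li}, and in higher codimension to Allen,
Andersson and Isenberg \cite{AAI}. Large plane waves were proved stable under perturbations
localized in all directions by Abbrescia and Wong \cite{AW} for $n\ge3$, and by Liu and
Zhou \cite{LZ} for $n=2$. Such perturbations disperse in every direction.

Nonlinear waves in waveguides were studied by Lesky and Racke \cite{LR} and by Metcalfe,
Sogge and Stewart \cite{MSS}, who use the decay provided by several unbounded directions.
Huneau and Stingo \cite{HS} treated quasilinear systems on $\R^3\times\mathbb S^1$. The
closest result we know is that of Hou, Tao and Yin \cite{HTY}, which includes the membrane
equation on $\R^2\times\mathbb S^1$. There the average still decays and the Klein--Gordon
part decays like $t^{-1}$. We know of no global result for general localized data when
only one direction is unbounded. For the cubic Schr\"odinger equation on $\R\times\T$,
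which is semilinear and has no non-decaying mode, the dynamics was described by Hani,
Pausader, Tzvetkov and Visciglia \cite{HPTV}.

\subsection{The characteristic geometry}

Put $t_0=R+1$ and
\[
u_\pm=t+t_0\pm y,\qquad L_\pm=\p_t\pm\p_y,\qquad\text{so that}\quad L_\mp u_\pm=0 .
\]
Causal vectors of $g$ are causal for $\eta$. Therefore $\psi=\phi-\phi^0$ is supported in
$\{u_+\ge1,\ u_-\ge1\}$. Where $u_\pm>0$ we define
\[
\rho=\sqrt{u_+u_-},\qquad\tau=\log\rho,\qquad\theta=\tfrac12\log(u_+/u_-).
\]
Then $\eta=-d\rho^2+\rho^2d\theta^2+|dx|^2$ and $u_\pm L_\pm=\p_\tau\pm\p_\theta$. On the
support of $\psi$ we have
\begin{equation}\label{supp}
e^{|\theta|}\le\rho,\qquad 1+t\le\rho e^{|\theta|}.
\end{equation}
We use the orthonormal frame
\[
e_0=\p_\rho,\qquad e_1=\rho^{-1}\p_\theta,\qquad e_{1+k}=\p_{x_k}\quad(1\le k\le d),
\]
and write $D\phi=(e_a\phi)_a$. The indices $a,b$ run from $0$ to $d+1$ and are raised with
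$\eta$. The indices $i,j$, when attached to the frame, run from $1$ to $d+1$. The fields
$\p_\theta$ and $\p_{x_k}$ commute with the frame, and $e_0\pm e_1=e^{\pm\theta}L_\pm$.

\subsection{Main theorem (second version)}

Fix $0<\delta\le1/100$ and let $\nu=\frac12-3\delta$.

\begin{theorem}[Second version, with estimates]\label{second}
In Theorem \ref{first} one can choose $\eps_0$ and a constant $C_*$, depending only on
$\T,q,R,\delta$ and an upper bound for $\|f'_\pm\|_{C^{N_*+2}}$, so that for $t\ge0$
\begin{gather}
|\bar\psi|\le C_*\eps,\qquad|L_\pm\bar\psi|\le C_*\eps(1+|t\pm y|)^{-1-\nu},\label{main1}\\
|\wt\phi|+|\nabla_x\wt\phi|\le C_*\eps(1+t)^{-1/2},\qquad
|L_\pm\wt\phi|\le C_*\eps(1+t)^{-1/7}.\label{main2}
\end{gather}
\end{theorem}

The first rate in \eqref{main2} is that of the linear equation.

\subsection{Asymptotic stability: a scattering picture}

\begin{theorem}\label{scat}
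Let $\phi$ be the solution of Theorem \ref{second}.
\begin{enumerate}
\item[1)] {\bf(Convergence to two travelling waves)} There are Lipschitz maps
$f_\pm^\infty$ such that $f^\infty_\pm-f_\pm$ has supremum and total variation $O(\eps)$,
and
\[
\sup_{y,x}|\phi(t,y,x)-f_+^\infty(t+y)-f_-^\infty(t-y)|\le C_*\eps(1+t)^{-\nu}.
\]
\item[2)] {\bf(Absence of a cascade)} For every $\theta\in\R$ and $k>0$, the quantity
\[
\rho\sum_{\xi\in\Lambda^*,\ |\xi|=k}
\big(|\p_\rho\wh\phi(\rho,\theta,\xi)|^2+k^2|\wh\phi(\rho,\theta,\xi)|^2\big)
\]
has a finite limit as $\rho\to\infty$.
\end{enumerate}
\end{theorem}

\subsection{Global flows of the Chaplygin gas in ducts}

The Chaplygin gas has pressure $-1/\varrho$. With $s$ denoting time, its equations are
\begin{equation}\label{gas}
\p_s\varrho+\operatorname{div}(\varrho v)=0,\qquad
\p_sv+v\cdot\nabla v+\varrho^{-3}\nabla\varrho=0 .
\end{equation}
All characteristic fields are linearly degenerate. Majda \cite{Ma} conjectured that such
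systems typically do not form shocks from smooth data. The next theorem confirms this for
small potential flows in waveguides.

\begin{theorem}\label{chap}
Let $\T$ be admissible and $R\ge1$. There are $N'$ and $\eps_0>0$ with the following
property. Suppose that $(\varrho_0-1,v_0)$ is smooth, supported in $\{|y|\le R\}$, and of
size $\eps\le\eps_0$ in $H^{N'}(\R\times\T)$, and that $v_0$ is irrotational. Then
\eqref{gas} has a global smooth solution with these data. It satisfies
$|\varrho-1|+|v|=O(\eps)$, and the component of $v$ along $\T$ is $O(\eps(1+s)^{-1/2})$.

The same holds in the duct $\R\times\prod_{k=1}^d(0,l_k)$ with impermeable walls, if the
torus with periods $2l_k$ is admissible and the data extend smoothly by reflection in the
walls.
\end{theorem}

\subsection{Comments on the proof}\ 

\smallskip
\noindent$\bullet$ {\bf Separation of the two travelling waves}

\smallskip\noindent
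He, Xu and Yu \cite{HXY} proved the stability of Alfv\'en waves by viewing a
three-dimensional system as a pair of non-decaying waves in $1+1$ dimensions; see also
\cite{BSS,LYY}. Each wave is measured with a weight that is constant along its own
characteristics. The product of the two weights grows with time, so the interaction decays
although the waves do not.

We apply this idea to $\bar\phi$. The weighted waves are $u_\pm L_\pm\bar\phi$, and
suitable corrections $z_\pm$ of $u_\pm L_\pm\bar\psi$ play the role of the Els\"asser
variables. Integration along characteristics shows that they stay bounded. The product of
the weights is $\rho^2$, and the frame $e_a$ shares this gain equally between the two
waves. Thus $D\bar\phi=O(\rho^{-1})$, whatever the size of $f_\pm$. In this frame the
non-decaying part is \emph{smaller} than the Klein--Gordon part, which is
$O(\rho^{-1/2})$. For this reason, unlike \cite{HXY}, we can work with the flat
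characteristics.

\smallskip
\noindent$\bullet$ {\bf The waves that do not separate}

\smallskip\noindent
At fixed $\theta$, the function $\rho^{1/2}\wt\phi$ solves a wave equation on $\T$ with a
cubic term of size $\rho^{-1}$. This reduction goes back to Klainerman \cite{Kl} and Delort
\cite{De}. Cuccagna \cite{Cu} used it in only some of the variables, as we do. A normal
form in the sense of Shatah \cite{Sh} removes the quartets of type (a). It loses
derivatives, which the energy estimate supplies. The null structure removes type (b), and a
symmetry removes type (c). The use of a resonant system on the cross-section comes from
\cite{HPTV}. The idea that a non-resonance condition rules out a cascade comes from
Gr\'ebert, Paturel and Thomann \cite{GPT}.

\smallskip
\noindent$\bullet$ {\bf A time-dependent scale for $\p_\theta$}

\smallskip\noindent
Long-range phase corrections depend on $\theta$, so we cannot expect bounded
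$\theta$-derivatives. A quasilinear energy estimate, however, needs a Lipschitz bound
without loss. We therefore measure regularity with $\rho^{-\delta}\p_\theta$, and recover
the Lipschitz bound from a separate estimate for one $\theta$-derivative.

\smallskip
Section 2 contains the a priori estimates and proves Theorems \ref{first} and
\ref{second}. Section 3 proves the remaining statements.

\subsection{Further remarks}\label{further}

We leave three questions open.

\smallskip
{\bf(Problem 1)} Treat the tori that are not admissible. The square torus with
$\Lambda^*=\Z^2$ is one, as the quartet $(5;3,4)$, $(5;3,-4)$, $(-8;-8,0)$, $(-2;2,0)$
shows. We do not know whether Theorem \ref{first} holds there.

\smallskip
{\bf(Problem 2)} Replace compact support in $y$ by polynomial decay.

\smallskip
{\bf(Problem 3)} Treat ducts with curved cross-sections.

\section{Main a priori estimates}

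\subsection{Ansatz for the continuity argument}

With $r$ as in Definition \ref{adm}, set
\[
s_0=2d+1,\qquad s_1=2s_0+r+5,\qquad N=s_1+4,\qquad N_*=N+d+3 .
\]
Let $\kappa>0$ be a small number, to be fixed in Proposition \ref{high}, and let
$\rho_0=\kappa^{-2}\ge t_0$. The letter $C$ denotes constants that depend only on the
quantities listed in Theorem \ref{second}. The constants implicit in $\lesssim$ may also
depend on $\kappa$. No constant depends on $\eps$ or on the time of existence, and $\eps_0$
is chosen last.

The slices $\{t=\mathrm{const}\}$ are spacelike for $g$. We use the standard local theory
of quasilinear wave equations \cite[Ch.~16]{Ta}: existence, uniqueness in domains of
dependence, stability of a smooth solution on a bounded time interval, and continuation as
long as a high Sobolev norm stays bounded and the equation stays uniformly hyperbolic. For
small $\eps$, it gives a solution on $0\le t\le\rho_0^2+1$ with
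\begin{equation}\label{local}
\|\psi\|_{C^{N+1}}\lesssim\eps .
\end{equation}
This slab contains the part of the support of $\psi$ in $\{\rho\le\rho_0\}$. We continue the
solution from $\rho=\rho_0$, using $\rho$ as time. Define
\[
\Psi=\rho^{1/2}\psi,\qquad U=\Big(e_0\Psi,\dots,e_{d+1}\Psi,\frac\Psi{2\rho}\Big).
\]
We assume that the solution exists for $\rho_0\le\rho\le\rho_*$, and that there
\begin{equation}\label{ansatz}
\boxed{\ \|U(\rho,\theta,\cdot)\|_{H^{s_0}(\T)}\le\kappa e^{-|\theta|/2},\qquad
|\p_\theta U|\le\kappa\rho^\delta .\ }
\end{equation}
By \eqref{local} this holds for $\rho_*$ close to $\rho_0$. We shall replace $\kappa$ by
$O(\eps)$ in both inequalities. Throughout Sections 2.2--2.6 we assume \eqref{ansatz}. Note
that it implies
\begin{equation}\label{lip}
\|U\|_{W^{d+1,\infty}(\T)}+|e_1U|\le C\kappa .
\end{equation}

\subsection{Preliminary estimates}

Let $\nabla^2_{ab}$ denote the components of the Hessian of $\eta$. They equal $e_ae_b$,
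except that
\[
\nabla^2_{10}=e_1e_0-\rho^{-1}e_1=e_0e_1,\qquad\nabla^2_{11}=e_1e_1-\rho^{-1}e_0 .
\]

\begin{lemma}[{\bf Background}]\label{back}
For $k\le N+1$ we have $|\p_\theta^kD\phi^0|\le C\rho^{-1}$ and
$|\p_\theta^k\nabla^2_{ab}\phi^0|\le C\rho^{-2}$.
\end{lemma}

\begin{proof}
We have $(\p_\tau\pm\p_\theta)\phi^0=2u_\pm f_\pm'(u_\pm-t_0)$. On the support of this
function $1\le u_\pm\le t_0$, so all its derivatives in $(\tau,\theta)$ are bounded. Now use
$e_0=\rho^{-1}\p_\tau$ and $e_1=\rho^{-1}\p_\theta$.
\end{proof}

We write $g^{ab}=\eta^{ab}-H^{ab}(D\phi)$. The function $H$ is analytic near $0$, and
\[
H^{ab}(D\phi)=e^a\phi\cdot e^b\phi+O(|D\phi|^4).
\]
With constant linear maps $\ell$ and $\ell_{ab}$,
\begin{equation}\label{ell}
D\phi=D\phi^0+\rho^{-1/2}\ell(U),\qquad
\rho^{1/2}\nabla^2_{ab}\psi=e_ae_b\Psi+\rho^{-1}\ell_{ab}(U).
\end{equation}
Call a function of $(\rho,\theta,U)$ \emph{regular} if its derivatives in $(\theta,U)$ of
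order at most $N+1$ are bounded by $C$ for $\rho\ge\rho_0$ and $|U|\le1$.

\begin{lemma}[{\bf Equations}]\label{eqs}
There are regular matrices $A_1,A_2$ such that
\begin{gather}
\Psi_{\rho\rho}-\Delta_x\Psi-\rho^{-2}\big(\p_\theta^2-\tfrac14\big)\Psi
=-H^{ab}(D\phi)e_ae_b\Psi+\rho^{-2}A_1U,\label{E1}\\
\mathcal P\Psi:=\Psi_{\rho\rho}-2\bb^ie_i\Psi_\rho-\cc^{ij}e_ie_j\Psi+\frac\Psi{4\rho^2}
=\rho^{-2}A_2U,\label{E2}
\end{gather}
where $\bb^i=-H^{0i}/(1+H^{00})$ and $\cc^{ij}=(\delta^{ij}-H^{ij})/(1+H^{00})$. If $G$ is
one of the functions $\rho\bb^i$, $\rho(\cc^{ij}-\delta^{ij})$, then $G$ is regular and
$|\p_\theta^kG(\rho,\theta,0)|\le C\kappa$ for $k\le N+1$.
\end{lemma}

\begin{proof}
Subtracting the equations for $\phi$ and $\phi^0$ gives
\[
\eta^{ab}\nabla^2_{ab}\psi=H^{ab}(D\phi)\nabla^2_{ab}\psi
+\big(H^{ab}(D\phi)-H^{ab}(D\phi^0)\big)\nabla^2_{ab}\phi^0 .
\]
Multiply by $-\rho^{1/2}$. The left side becomes the left side of \eqref{E1}. As $H$
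vanishes to second order, \eqref{ell} and Lemma \ref{back} show that $\rho H(D\phi)$ is
regular. They also show that the last term, after this multiplication, is $\rho^{-2}$ times
a regular matrix applied to $U$. This proves \eqref{E1}. Dividing by $1+H^{00}$ and using
$[e_0,e_1]=-\rho^{-1}e_1$ gives \eqref{E2}. At $U=0$, the function $G$ and its
$\theta$-derivatives are $O(\rho^{-1})$ by Lemma \ref{back}.
\end{proof}

We shall use the Moser inequalities \cite[Ch.~13]{Ta} on $\T$ and on $\R\times\T$. For
$|I|\le k\le N$, a regular $A$ and $|U|\le1$, they read
\begin{equation}\label{moser}
\begin{gathered}
\|FV\|_{H^k}\le C(\|F\|_\infty\|V\|_{H^k}+\|F\|_{H^k}\|V\|_\infty),\qquad
\|AU\|_{H^k}\le C\|U\|_{H^k},\\
\|[\p^I,F]V\|_{L^2}\le C(\|\nabla F\|_\infty\|V\|_{H^{k-1}}+\|F\|_{H^k}\|V\|_\infty).
\end{gathered}
\end{equation}

\subsection{Energy estimates for the linear equation}

Norms without further indication in this and the next subsection are those of
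$L^2(\R\times\T,d\theta\,dx)$. For $\chi$ compactly supported in $\theta$, put
\[
E[\chi]^2=\int\mathfrak e\,d\theta\,dx,\qquad
\mathfrak e=|\chi_\rho|^2+\cc^{ij}e_i\chi\cdot e_j\chi+\frac{|\chi|^2}{4\rho^2}.
\]

\begin{lemma}\label{lin}
We have $\frac d{d\rho}E[\chi]\le C\kappa\rho^{-1}E[\chi]+\|\mathcal P\chi\|$.
\end{lemma}

\begin{proof}
A direct computation gives
\begin{align*}
\p_\rho\mathfrak e={}&2\chi_\rho\cdot\mathcal P\chi+2\bb^ie_i|\chi_\rho|^2
+2\cc^{ij}e_i(\chi_\rho\cdot e_j\chi)+(\p_\rho\cc^{ij})e_i\chi\cdot e_j\chi\\
&-2\rho^{-1}\cc^{1j}e_1\chi\cdot e_j\chi-\tfrac12\rho^{-3}|\chi|^2 .
\end{align*}
By \eqref{lip} and \eqref{E2}, $|\p_\rho U|\le C\kappa$. Hence
$|D\phi|+|e_aD\phi|\le C\kappa\rho^{-1/2}$, and so
\[
|\cc^{ij}-\delta^{ij}|+|e_a\bb^i|+|e_a\cc^{ij}|\le C\kappa\rho^{-1}.
\]
Integrate by parts in the second and third terms. The fifth term is at most
$-2\rho^{-1}|e_1\chi|^2+C\kappa\rho^{-2}\mathfrak e$, and the last is nonpositive.
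\end{proof}

\subsection{Energy estimates on higher order terms}

Define
\[
\|V\|_k^2=\sum_{n+|I|\le k}\rho^{-2\delta n}\|\p_\theta^n\p_x^IV\|^2 .
\]

\begin{proposition}\label{high}
If $\kappa$ is small enough, then $\|U\|_N\lesssim\eps\rho^{\delta/4}$, and
\begin{gather}
\sup_\theta\|\p_\theta^nU\|_{H^{s_1+1}(\T)}\lesssim\eps\rho^{3\delta}\quad(n=0,1,2),
\label{rough}\\
|\p_\theta U|\lesssim\eps\rho^\delta .\label{imp1}
\end{gather}
\end{proposition}

\begin{proof}
{\bf Step 1. The top order.} Apply $\p^J=\p_\theta^n\p_x^I$, $n+|I|\le N$, to \eqref{E2}.
Then $\mathcal P\p^J\Psi$ is the sum of $\rho^{-2}\p^J(A_2U)$ and of terms
$\rho^{-1}[\p^J,G]V$. Here $G$ is as in Lemma \ref{eqs}, and $V$ is a constant multiple of a
component of $e_iU$.

At fixed $\rho$, the norm $\|\cdot\|_k$ is a multiple of the usual $H^k$ norm in the
variables $(\rho^\delta\theta,x)$, and the factor does not depend on $k$. So \eqref{moser}
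holds for these norms, with $\nabla=(\rho^{-\delta}\p_\theta,\nabla_x)$ and with the same
constants. Split $G=G|_{U=0}+G_1$. The derivatives of the first part are bounded by
$C\kappa$. By \eqref{ansatz}, \eqref{lip} and \eqref{moser},
\[
\|\nabla G_1\|_\infty+\|V\|_\infty\le C\kappa,\qquad\|G_1\|_N+\|V\|_{N-1}\le C\|U\|_N .
\]
Since $\rho^{-1}\le\kappa$, we obtain
$\rho^{-\delta n}\|\mathcal P\p^J\Psi\|\le C\kappa\rho^{-1}\|U\|_N$.

The sum $\sum_J\rho^{-\delta n}E[\p^J\Psi]$ is comparable to $\|U\|_N$, and its weights are
nonincreasing. Lemma \ref{lin}, Gronwall's inequality and \eqref{local} give
\begin{equation}\label{top}
\|U\|_N\lesssim\eps\rho^{C_1\kappa},
\end{equation}
with $C_1$ independent of $\kappa$. If $C_1\kappa\le\delta/4$, then \eqref{rough} follows
from $\sup_\theta|V|^2\le2\|V\|_{L^2_\theta}\|\p_\theta V\|_{L^2_\theta}$, because
$s_1+1=N-3$.

\smallskip
{\bf Step 2. One $\theta$-derivative.} Let $X=\sum_{|I|\le d}E[\p_\theta\p_x^I\Psi]$, which
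is comparable to $\|\p_\theta U\|_{L^2_\theta H^d_x}$. For $|I|\le d$,
\[
[\p_\theta\p_x^I,G]V=\p_x^I\big((G_U\p_\theta U)V\big)+\p_x^I(G_\theta V)
+[\p_x^I,G]\p_\theta V,
\]
where $G_U$ and $G_\theta$ are the partial derivatives of $G(\rho,\theta,U)$. By
\eqref{lip} and \eqref{rough}, $\|V\|_{W^{d,\infty}(\T)}\le C\kappa$ when $\eps$ is small.
So the first term has norm at most $C\kappa X$. The second has norm at most $C\|U\|_N$.

In the third term at least one $x$-derivative falls on $G$, which gives a factor
$C\kappa$. If $V$ is an $x$-derivative of $U$, this term is therefore at most $C\kappa X$.
If $V$ is a component of $e_1U$, it is at most $C\rho^{-1+2\delta}\|U\|_N$. Finally,
$\|\p_\theta\p_x^I(A_2U)\|\le C\rho^\delta\|U\|_N$. Lemma \ref{lin} yields
\[
X'\le C\kappa\rho^{-1}X+C\rho^{-1}\|U\|_N .
\]
With \eqref{top}, we get $X\lesssim\eps\rho^{C_2\kappa}$ for some $C_2>C_1$ independent of
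$\kappa$.

We now fix $\kappa$ so that $C_2\kappa\le\delta/4$. Interpolation in $\theta$ gives
\[
|\p_\theta U|\lesssim\|\p_\theta U\|_{L^2_\theta H^d_x}^{3/4}
\|\p_\theta^3U\|_{L^2_\theta H^d_x}^{1/4}\lesssim\eps\rho^{3\delta/4+\delta/4}.
\qedhere
\]
\end{proof}

\subsection{Estimates on the two travelling waves}

\begin{proposition}\label{mean}
On the support of $\psi$ we have
\begin{equation}\label{meanest}
|u_\pm L_\pm\bar\psi|\lesssim\eps u_\pm^{-\nu},\qquad|\bar\psi|\lesssim\eps .
\end{equation}
Consequently $|D\bar\phi|\lesssim\rho^{-1}$ and $|\bar U|\lesssim\eps\rho^{-1/2}$.
\end{proposition}

\begin{proof}
The current in \eqref{div} has frame components $e^a\phi+K^a(D\phi)$, where $K^a$ is analytic
and vanishes to third order at $0$. Let $Q^a$ be the average over $\T$ of
$K^a(D\phi)-K^a(D\phi^0)$. The divergence of a field $J$ is
$\rho^{-1}\p_\rho(\rho J^0)+\rho^{-1}\p_\theta J^1$ plus a divergence in $x$. Subtract
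\eqref{div} for $\phi$ and $\phi^0$, and average:
\[
\p_\tau\big(\p_\tau\bar\psi-\rho Q^0\big)=\p_\theta\big(\p_\theta\bar\psi+\rho Q^1\big).
\]
Hence the functions $z_\pm=u_\pm L_\pm\bar\psi-\rho Q^0$ satisfy the transport equations
\begin{equation}\label{transport}
(\p_\tau\mp\p_\theta)z_\pm=\rho\,\p_\theta(Q^1\pm Q^0).
\end{equation}

By \eqref{ansatz}, \eqref{supp} and Lemma \ref{back}, the quantities $U$,
$\rho^{1/2}D\phi^0$ and $\rho^{1/2}\p_\theta D\phi^0$ are $O(e^{-|\theta|/2})$ on the support
of $\psi$. Each of $Q^a$ and $\p_\theta Q^a$ is bounded by $\rho^{-3/2}$ times two such
factors times $\sup_x(|U|+|\p_\theta U|)$. Thus \eqref{rough} and $u_\pm=\rho e^{\pm\theta}$
give
\[
\rho\big(|Q^a|+|\p_\theta Q^a|\big)\lesssim\eps\rho^{-\nu}e^{-|\theta|}
\le\eps u_\pm^{-\nu}e^{-|\theta|/2}.
\]
Along a characteristic of \eqref{transport}, $u_\pm$ is constant and $|d\tau|=|d\theta|$. The
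source is therefore integrable, with integral $O(\eps u_\pm^{-\nu})$. At $\rho=\rho_0$, the
function $z_\pm$ is $O(\eps)$ and is supported in $u_\pm\le\rho_0^2$. This proves the first
bound in \eqref{meanest}.

For the second, integrate $L_+\bar\psi$ backwards along $u_-=\mathrm{const}$, until
$u_+=1$ or $\rho=\rho_0$. The last assertion follows from
$\rho(e_0\pm e_1)=u_\pm L_\pm$ and Lemma \ref{back}.
\end{proof}

\subsection{Estimates on the transverse waves}

Here $\theta$ is fixed, $\rho\ge e^{|\theta|}$, and all norms are taken on $\T$.

\subsubsection{The reduced equation}

For $a,b\ne1$ let $S_{ab}=e_ae_b\wt\Psi$, except that $S_{00}=\Delta_x\wt\Psi$. Each
$S_{ab}$ is a linear combination of components of $\nabla_xU$.

\begin{lemma}\label{red}
The function $F=\wt\Psi_{\rho\rho}-\Delta_x\wt\Psi$ is the mean-free part of
\[
-\rho^{-1}\sum_{a,b\ne1}(e^a\wt\Psi\cdot e^b\wt\Psi)S_{ab}+\mathcal R,\qquad\text{where}
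\quad\|\mathcal R\|_{H^{s_1}}\lesssim\eps\rho^{-7/5}e^{-|\theta|/2}.
\]
In particular $\|F\|_{H^{s_1}}\lesssim\eps\rho^{-9/10}$.
\end{lemma}

\begin{proof}
All norms are in $H^{s_1}$. From \eqref{ell}, \eqref{moser} and \eqref{rough},
\[
\|H^{ab}\|\lesssim\rho^{-1+3\delta},\qquad
\|H^{ab}-e^a\phi\cdot e^b\phi\|\lesssim\rho^{-2+3\delta},\qquad
\|e_1e_a\Psi\|+\|e_ae_1\Psi\|\lesssim\eps\rho^{-1+3\delta}.
\]
Then \eqref{E2} gives $\|\Psi_{\rho\rho}-\Delta_x\Psi\|\lesssim\eps\rho^{-1+6\delta}$. Take
the mean-free part of \eqref{E1}. Each of the following contributes
$O(\eps\rho^{-2+9\delta})$:
\begin{itemize}
\item $\rho^{-2}(\p_\theta^2-\frac14)\wt\Psi$, by Poincar\'e's inequality and
\eqref{rough}, and $\rho^{-2}A_1U$;
\item the terms $H^{ab}e_ae_b\Psi$ with $a=1$ or $b=1$;
\item the replacement of $e_ae_b\Psi$ by $S_{ab}$ in the other terms;
\item the subsequent replacement of $H^{ab}$ by $e^a\phi\cdot e^b\phi$.
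\end{itemize}
For $a\ne1$ we have
\[
e_a\phi=\rho^{-1/2}e_a\wt\Psi+\delta_{a0}\big(\p_\rho\bar\phi-\tfrac12\rho^{-3/2}\wt\Psi\big),
\]
and $|\p_\rho\bar\phi|\lesssim\rho^{-1}$ by Proposition \ref{mean}. Insert this in
$(e^a\phi\cdot e^b\phi)S_{ab}$. The terms containing $\rho^{-3/2}\wt\Psi$, or containing
$\p_\rho\bar\phi$ twice, are again $O(\eps\rho^{-2+9\delta})$.

Apart from the main term, there remain terms of the form $O(\rho^{-3/2})\,e_a\wt\Psi\,S_{0b}$,
with a coefficient independent of $x$. By the product inequality in \eqref{moser}, with
\eqref{ansatz} for the $L^\infty$ norms and \eqref{rough} for the others, they are
$O(\eps\rho^{-3/2+3\delta}e^{-|\theta|/2})$. We conclude using $9\delta\le1/10$ and
$\rho^{-1/2}\le e^{-|\theta|/2}$.
\end{proof}

\subsubsection{The resonant terms}

For $p=(\omega,\xi)\in\mathcal K$ define
\[
w_p=\frac12\Big(\wh\Psi(\xi)+\frac{\p_\rho\wh\Psi(\xi)}{i\omega}\Big)\in\mathbb C^q .
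\]
Then $w_{-p}$ is the complex conjugate of $w_p$, and
\begin{equation}\label{w}
\wt\Psi=\sum_pw_pe^{i\xi\cdot x},\qquad\wt\Psi_\rho=\sum_pi\omega w_pe^{i\xi\cdot x},\qquad
\p_\rho w_p=i\omega w_p+\frac{\wh F(\xi)}{2i\omega}.
\end{equation}
Let $\mu$ be an even function with $0\le\mu(\omega)\le|\omega|^{2s_0}$, and put
\[
I_\mu=\sum_p\mu(\omega)\omega^2|w_p|^2
=\frac12\sum_{\xi\ne0}\mu(|\xi|)\big(|\p_\rho\wh\Psi(\xi)|^2+|\xi|^2|\wh\Psi(\xi)|^2\big).
\]
Let $\mathcal N=I_\mu^{1/2}$ for the choice $\mu=|\omega|^{2s_0}$. It is comparable to
$\|(\wt\Psi_\rho,\nabla_x\wt\Psi)\|_{H^{s_0}}$.

Write $\langle p,p'\rangle=-\omega\omega'+\xi\cdot\xi'$, and extend the dot product of
$\R^q$ bilinearly to $\mathbb C^q$. To a quartet we attach
\[
W=\langle p_1,p_3\rangle\langle p_2,p_3\rangle\,(w_{p_1}\cdot w_{p_2})(w_{p_3}\cdot w_{p_4}).
\]
By \eqref{w}, $\p_\rho I_\mu=i\sum_p\mu(\omega)\omega\,\wh F(-\xi)\cdot w_p$. Lemma
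\ref{red} turns this into
\begin{equation}\label{dI}
\p_\rho I_\mu=-\frac i\rho\sum_{\text{quartets}}\mu(\omega_4)\omega_4W
+O\big(\mathcal N\|\mathcal R\|_{H^{s_0}}\big).
\end{equation}
The sums converge absolutely, since the solution is smooth.

\begin{lemma}[{\bf Cancellation}]\label{cancel}
The quartets with $\Omega=0$ contribute zero to the sum in \eqref{dI}.
\end{lemma}

\begin{proof}
For these quartets, $p_1,\dots,p_4$ are null vectors with sum zero. Squaring
$p_1+p_3=-(p_2+p_4)$ and $p_2+p_3=-(p_1+p_4)$ gives
\[
\langle p_1,p_3\rangle=\langle p_2,p_4\rangle,\qquad
\langle p_2,p_3\rangle=\langle p_1,p_4\rangle .
\]
So $W$ is invariant under the permutations $(12)(34)$, $(13)(24)$ and $(14)(23)$ of the
indices. Averaging over this group, we may replace $\mu(\omega_4)\omega_4$ by
$\frac14\sum_{j=1}^4\mu(\omega_j)\omega_j$. In case (c) of Definition \ref{adm} this
number vanishes, because $\mu$ is even. In case (b) all the products
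$\langle p_j,p_k\rangle$ vanish, and so $W=0$.
\end{proof}

\subsubsection{Completion of the estimates on the transverse waves}

\begin{proposition}\label{osc}
We have $\|\wt U\|_{H^{s_0}}\lesssim\eps e^{-4|\theta|/5}$. For each $\mu$ there is a
function $\mathcal Q_\mu$ such that
\begin{equation}\label{nf}
|\mathcal Q_\mu|\lesssim\eps\rho^{9\delta}\mathcal N,\qquad
\big|\p_\rho(I_\mu+\rho^{-1}\mathcal Q_\mu)\big|
\lesssim\eps\rho^{-13/10}e^{-|\theta|/2}\mathcal N .
\end{equation}
\end{proposition}

\begin{proof}
Set
\[
\mathcal Q_\mu=\sum_{\Omega\ne0}\Omega^{-1}\mu(\omega_4)\omega_4W .
\]
This is a quadrilinear form in $w$. The quartets in the sum are of type (a), so its
coefficients are $O(M^{2s_0+5+r})=O(M^{s_1})$. Since the $\xi_j$ have sum zero, $M$ is at
most three times the largest of \emph{any} three of the $|\xi_j|$. Write
$\|w\|_{h^{s_1}}^2=\sum_p|\xi|^{2s_1}|w_p|^2$; this norm dominates the $\ell^1$ norm. By
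Young's inequality, the form is bounded by the $\ell^2$ norm of any one argument times the
$h^{s_1}$ norms of the other three.

We have $\|w\|_{\ell^2}\lesssim\mathcal N$, and $\|w\|_{h^{s_1}}\lesssim\eps\rho^{3\delta}$
by \eqref{rough}. This gives the first bound in \eqref{nf}.

Now differentiate $\rho^{-1}\mathcal Q_\mu$ using \eqref{w}. The terms $i\omega_jw_{p_j}$
produce $i\rho^{-1}\sum_{\Omega\ne0}\mu(\omega_4)\omega_4W$. By Lemma \ref{cancel}, this
cancels the sum in \eqref{dI}. In each term containing $\wh F$, we put $\wh F/\omega$ in
$h^{s_1}$ and one factor $w$ in $\ell^2$. By Lemma \ref{red},
\[
\big|\p_\rho(I_\mu+\rho^{-1}\mathcal Q_\mu)\big|\lesssim\eps\mathcal N
\big(\rho^{-7/5}e^{-|\theta|/2}+\rho^{-2+9\delta}+\rho^{-19/10+6\delta}\big).
\]
The second bound in \eqref{nf} follows, as $\rho^{-1/2}\le e^{-|\theta|/2}$.

Take $\mu=|\omega|^{2s_0}$ and integrate from $\rho_\theta=\max(\rho_0,e^{|\theta|})$. If
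$e^{|\theta|}\ge\rho_0$, then $\mathcal N(\rho_\theta)=0$ by \eqref{supp}. Otherwise
$\mathcal N(\rho_\theta)\lesssim\eps\lesssim\eps e^{-4|\theta|/5}$. The supremum
$\mathcal N_*$ of $\mathcal N$ over $[\rho_\theta,\rho_*]$ therefore satisfies
\[
\mathcal N_*^2\lesssim\eps^2e^{-8|\theta|/5}
+\eps\mathcal N_*\big(\rho_\theta^{-3/10}e^{-|\theta|/2}+\rho_\theta^{-1+9\delta}\big)
\lesssim\eps^2e^{-8|\theta|/5}+\eps e^{-4|\theta|/5}\mathcal N_* .
\]
Hence $\mathcal N\lesssim\eps e^{-4|\theta|/5}$. The two remaining components of $\wt U$ are
$\rho^{-1}\p_\theta\wt\Psi$ and $\wt\Psi/(2\rho)$. By Poincar\'e's inequality and
\eqref{rough}, they are $O(\eps\rho^{-1+3\delta})$ in $H^{s_0}$, which suffices.
\end{proof}

\subsection{Proof of Theorems \ref{first} and \ref{second}}\ 

{\bf Step 1.} {\it Improving the ansatz.} Propositions \ref{mean} and \ref{osc}, with
\eqref{supp}, give $\|U\|_{H^{s_0}(\T)}\lesssim\eps e^{-|\theta|/2}$. By \eqref{imp1},
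$|\p_\theta U|\lesssim\eps\rho^\delta$. For small $\eps_0$, both inequalities in
\eqref{ansatz} thus hold with $\kappa/2$ in place of $\kappa$.

{\bf Step 2.} {\it Existence and uniqueness.} By Proposition \ref{high}, the $H^N$ norm of
$U$ is bounded on bounded intervals of $\rho$. Also $D\phi$ is small, so \eqref{E2} is
uniformly hyperbolic there. By continuity, the solution exists and satisfies
\eqref{ansatz} for all $\rho\ge\rho_0$. By local uniqueness it agrees with the solution in
\eqref{local} where both are defined, and with $\phi^0$ where $\min(u_+,u_-)\le1$. These
three regions cover $\{t\ge0\}$. Uniqueness follows from the local theory.

{\bf Step 3.} {\it The estimates.} For $\rho\le\rho_0$ they follow from \eqref{local}. Let
$\rho\ge\rho_0$. On the support of $\psi$, $u_\pm$ is comparable to $1+|t\pm y|$, so
\eqref{main1} is \eqref{meanest}. We have $\wt\phi=\rho^{-1/2}\wt\Psi$ and
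$L_\pm=e^{\mp\theta}(e_0\pm e_1)$. Proposition \ref{osc} and \eqref{supp} give
\begin{gather*}
|\wt\phi|+|\nabla_x\wt\phi|\lesssim\eps\rho^{-1/2}e^{-4|\theta|/5}\le\eps(1+t)^{-1/2},\\
|L_\pm\wt\phi|\lesssim\eps\rho^{-1/2}e^{|\theta|/5}\le\eps(\rho e^{|\theta|})^{-3/20}
\le\eps(1+t)^{-1/7}.
\end{gather*}
This is \eqref{main2}.\qed

\section{Proof of the remaining results}

\subsection{Proof of Theorem \ref{scat}}

\subsubsection{The first statement}
Regard $\bar\psi$ as a function of $(u_+,u_-)$. It vanishes if $\min(u_+,u_-)\le1$, and
elsewhere $|\p_{u_\pm}\bar\psi|\lesssim\eps u_\pm^{-1-\nu}$. The limits along
characteristics
\[
h_+(u_+)=\lim_{u_-\to\infty}\bar\psi,\qquad h_-(u_-)=\lim_{u_+\to\infty}\bar\psi
\]
therefore exist. They vanish on $(-\infty,1]$, and are Lipschitz with
$|h_\pm'(u)|\lesssim\eps u^{-1-\nu}$. Moreover
\[
|\bar\psi-h_\pm(u_\pm)|\lesssim\eps u_\mp^{-\nu}\qquad\text{for }u_\mp\ge1 .
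\]
Taking $u_+=u_-\to\infty$, we see that $h_+$ and $h_-$ have the same limit $h_\infty$ at
$+\infty$.

If $y\ge0$, then $u_+\ge1+t$. So $\bar\psi-h_-(u_-)$ and $h_+(u_+)-h_\infty$ are both
$O(\eps(1+t)^{-\nu})$. The case $y\le0$ is symmetric. Thus
\[
\bar\psi=h_+(u_+)+h_-(u_-)-h_\infty+O(\eps(1+t)^{-\nu}).
\]
Put $f_\pm^\infty=f_\pm+h_\pm(\cdot+t_0)-h_\infty/2$, and use \eqref{main2} for $\wt\phi$.

\subsubsection{The second statement}
Apply \eqref{nf} with $\mu(\omega)=k^{2s_0}$ for $|\omega|=k$, and $\mu=0$ otherwise. Since
$\mathcal N\lesssim\eps$, the function $I_\mu$ converges as $\rho\to\infty$. The quantity
in the theorem equals $2k^{-2s_0}I_\mu+O(\rho^{-1})$.\qed

\subsection{Proof of Proposition \ref{generic}}

Write $\Lambda^*=S\Z^d$ and $\mathfrak g=S^TS$, so that
$|Sn|^2=\ell_n(\mathfrak g):=n^T\mathfrak gn$. Let $\mathcal C$ be the open cone of positive
definite matrices, or that of positive diagonal matrices in the rectangular case. ``Almost
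every'' refers to Lebesgue measure on $\mathcal C$. Each $\ell_n$ is a linear form on
$\mathcal C$ with integer coefficients.

\smallskip
{\bf Step 1.} {\it A Diophantine condition.} Let $\|P\|$ be the largest absolute value of a
coefficient of $P$. We claim that, for each $\mathfrak g$ in question, there are
$\gamma_0,r_0>0$ such that
\begin{equation}\label{dio}
|P(\mathfrak g)|\ge\gamma_0\|P\|^{-r_0}
\end{equation}
for all nonzero homogeneous quartic polynomials $P$ on $\mathcal C$ with integer
coefficients.

For $d=1$ this is obvious. For $\mathfrak g=c\operatorname{diag}(1,2^{1/5})$, the number
$c^{-4}P(\mathfrak g)$ is a nonzero algebraic integer of $\mathbb Q(2^{1/5})$. Its norm is
at least $1$ in absolute value, so \eqref{dio} holds with $r_0=4$.

In general, fix a ball $B\subset\mathcal C$ and let $m=\dim\mathcal C$. The inequality of
Brudnyi and Ganzburg \cite{BG} states that
$\sup_B|P|\le(4m|B|/|E|)^4\sup_E|P|$ for measurable $E\subset B$ of positive measure. As
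$\|P\|\ge1$, it gives $|\{\mathfrak g\in B:|P|\le\epsilon\}|\le C_B\epsilon^{1/4}$. If there
are $K$ quartic monomials, then $O(h^{K-1})$ polynomials have $\|P\|=h$. The
Borel--Cantelli lemma gives \eqref{dio} almost everywhere, with $r_0=4(K+1)$.

\smallskip
{\bf Step 2.} {\it Small divisors.} Fix a quartet, with $\xi_j=Sn_j$. Regard
$k_j=\ell_{n_j}^{1/2}$ and $\Omega=\sum_j\pm k_j$ as analytic functions on $\mathcal C$. We
show that either $\Omega$ vanishes identically, or (a) holds at $\mathfrak g$. The product
\[
P=\prod_{\pm,\pm,\pm}(k_1\pm k_2\pm k_3\pm k_4)
\]
is even in each $k_j$. It is therefore a homogeneous quartic polynomial on $\mathcal C$
with integer coefficients, and $\|P\|=O(M^8)$. If $P\not\equiv0$, then \eqref{dio} bounds
each factor from below by a multiple of $M^{-8r_0-7}$.

If $P\equiv0$, one of the factors, say $\Omega'$, vanishes identically. After changing the
sign of $\Omega'$ if necessary, its signs differ from those of $\Omega$ in at most two
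places. So $\Omega=\Omega-\Omega'$ equals $0$, $\pm2k_i$ or $2(\pm k_i\pm k_j)$. The only
case in which it can be small and nonzero is $\pm2(k_i-k_j)$ with $\ell_{n_i}\ne\ell_{n_j}$.
Then \eqref{dio}, applied to $(\ell_{n_i}-\ell_{n_j})^4$, bounds it from below by a multiple
of $M^{-2r_0-1}$.

\smallskip
{\bf Step 3.} {\it Exact resonances.} Suppose that $\Omega\equiv0$. Group the four indices
according to proportionality of the forms $\ell_{n_j}$. On a generic half-line
$\mathfrak g_0+\sigma\mathfrak g_1$, with $\mathfrak g_0,\mathfrak g_1\in\mathcal C$, each
$k_j$ is a multiple of $(\sigma+\sigma_j)^{1/2}$, and different groups have different
$\sigma_j$. Such functions are linearly independent, since their branch points differ. So
$\sum\omega_j=0$ within each group, and no group has just one element. Two groups of two
elements give (c).

Suppose that there is one group. Then the $n_j$ are parallel, up to changes of sign of
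individual coordinates in the rectangular case. In either case there are a vector $n$,
numbers $\lambda_j\ne0$ and signs $s_{jl}$ such that
\[
\omega_j=\lambda_j\ell_n^{1/2},\qquad(n_j)_l=\lambda_js_{jl}\,(n)_l .
\]
We have $\sum_j\lambda_j=0$, and $\sum_j\lambda_js_{jl}=0$ whenever $(n)_l\ne0$. If
$s_{jl}$ is independent of $j$ for all such $l$, we obtain (b). Otherwise, for some $l$,
the sets $\{j:s_{jl}=1\}$ and $\{j:s_{jl}=-1\}$ are both nonempty, and $\sum\lambda_j=0$
over each. Each then has two elements, and we obtain (c).\qed

\subsection{Proof of Theorem \ref{chap}}

We use the correspondence of Bordemann and Hoppe \cite{BH}. Write $X=(y,x)$.

\smallskip
{\bf Step 1.} {\it From the gas to a membrane.} If $N'$ is large and $\eps$ is small,
\eqref{gas} has an irrotational solution for $|s|\le1$. The pair $(\varrho-1,v)$ is
$O(\eps)$ in $C^{N_*+2}$ and is supported in $|y|\le R+1$. The closed form $v$ vanishes near
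an end of the cylinder, so it is exact. Write $v=\nabla\Phi$, with $\Phi=s/2$ for
$y\le-R-1$. Then \eqref{gas} is equivalent to
\begin{equation}\label{pot}
\varrho=(2\Phi_s+|\nabla\Phi|^2)^{-1/2},\qquad
\p_s\varrho+\operatorname{div}(\varrho\nabla\Phi)=0 .
\end{equation}
This is the Euler--Lagrange equation of $\int(2\Phi_s+|\nabla\Phi|^2)^{1/2}\,ds\,dX$, which
is the area of the graph of $\Phi$ for the metric $-2\,ds\,d\Phi+|dX|^2$. In the coordinates
\[
t=\Phi+s/2,\qquad\phi=\Phi-s/2,
\]
that metric is $-dt^2+d\phi^2+|dX|^2$. So \eqref{pot} says that the hypersurface has zero
mean curvature. For $|t|\le1/2$ it is the graph of a small solution $\phi(t,X)$ of
\eqref{eq}, with $q=1$.

\smallskip
{\bf Step 2.} {\it Continuation.} We have $\phi=0$ for $y\le-R-1$, and $\phi$ equals a
constant $c=O(\eps)$ for $y\ge R+1$. Take $f_+=0$ and $f_-=c\zeta$, where $\zeta$ is a fixed
smooth function equal to $1$ on $(-\infty,-1]$ and to $0$ on $[-1/2,\infty)$. The data of
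$\phi-\phi^0$ at $t=0$ are supported in $|y|\le R+1$ and satisfy \eqref{small} with $O(\eps)$
in place of $\eps$. Theorem \ref{second} extends $\phi$ to all $t\ge0$, with
$|\phi|+|\p\phi|=O(\eps)$.

The map $t\mapsto s=t-\phi(t,X)$ is therefore invertible, and $s-t=O(\eps)$. The
hypersurface is then the graph of a global solution $\Phi(s,X)$ of \eqref{pot}, and
\[
v=\frac{\nabla\phi}{1-\phi_t},\qquad
\varrho=\frac{1-\phi_t}{\sqrt{1-\phi_t^2+|\nabla\phi|^2}} .
\]
The stated bounds follow from \eqref{main1} and \eqref{main2}.

\smallskip
{\bf Step 3.} {\it Ducts.} Extend the data to the torus with periods $2l_k$ by reflection,
with $\varrho$ even and with the normal component of $v$ odd across each wall. By
uniqueness the solution keeps these symmetries. Its normal velocity thus vanishes on the
walls.\qed

\end{document}
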